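\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tb}{\textbf}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\const}{const}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Bernoulli Hamiltonian diffeomorphisms of symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed connected symplectic four-manifold carries a smooth Hamiltonian whose flow is ergodic on each energy level strictly between its minimum and maximum. To do so we fill the volume by toric pieces and join them by one thin tube. We then perturb the time-one map of this flow. The result is a Bernoulli Hamiltonian diffeomorphism without zero Lyapunov exponents, arbitrarily $C^\infty$-close to the identity. This extends Katok's theorem on surfaces to all closed symplectic four-manifolds.
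\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and results}

\subsection{Bernoulli diffeomorphisms and the main result}

Let $f$ be a diffeomorphism of a closed manifold which preserves a smooth probability measure. It is \tb{Bernoulli} if it is measurably isomorphic to a Bernoulli shift. It is \tb{hyperbolic} if at almost every point none of its Lyapunov exponents is zero. All diffeomorphisms in this paper are $C^\infty$. The basic existence result is the following.

\begin{thm}[Katok \cite{Ka79}, Dolgopyat--Pesin \cite{DP}]\label{thm:KDP}
Every closed connected manifold of dimension at least two carries a volume-preserving hyperbolic Bernoulli diffeomorphism.
\end{thm}

\noindent The Bernoulli property alone is due to Brin--Feldman--Katok \cite{BFK}. See \cite{PC} for a survey of the existence problem. On an oriented surface a volume form is a symplectic form, so Katok's theorem raises the following question:
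\begin{center}
\emph{Does every closed connected symplectic manifold carry\\ a hyperbolic Bernoulli symplectomorphism?}
\end{center}
The proof of Theorem \ref{thm:KDP} does not adapt. It spreads a ball over a set of full measure, which Gromov's nonsqueezing theorem in general forbids. It also removes a single zero exponent, whereas symplectic exponents come in pairs $\pm\lambda$. We answer the question in dimension four.

\begin{thm}[\tb{Main result}]\label{thm:main}
Let $(M,\omega)$ be a closed connected symplectic four-manifold. Every $C^\infty$-neighborhood of the identity contains a Hamiltonian diffeomorphism which is hyperbolic and Bernoulli with respect to the normalized volume $\omega\wedge\omega$.
\end{thm}

\begin{rem}
Nothing is assumed about the topology of $M$, and the class $[\omega]$ may be irrational. Higher dimensions are not treated here.
\end{rem}

\subsection{Standard pieces and an overview of the proof}

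Our construction resembles the scheme which Dickstein--Zapolsky \cite{DZ}, building on Schlenk \cite{Sc}, use to constrain symplectic quasi-states. They cover most of a measure by standard pieces and join the pieces by thin tubes. Then they implant an explicit integrable system, and they extract a measure-theoretic conclusion from small local Hamiltonian perturbations of it.

We take from this scheme the idea of covering the measure by standard pieces. The pieces in \cite{DZ} are cubes which miss a set of small measure, and ergodicity allows no such loss. Our pieces are toric, they come from Opshtein's singular polarizations \cite{Op}, and they miss only a null set. Also, our tube acts on the dynamics. It runs along a tree through all the pieces, and it twists the integrable flow across its invariant tori. The outcome is the following.

\begin{thm}\label{thm:flow}
Let $(M,\omega)$ be a closed connected symplectic four-manifold. There is a continuous function $\wh E\colon M\to[0,1]$ such that $U=\{0<\wh E<1\}$ has full measure, $\wh E|_U$ is a smooth submersion, and on every level in $U$ the flow of $\wh E$ is ergodic and has a positive Lyapunov exponent.
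\end{thm}

If $h'$ is positive on $(0,1)$ and decays fast enough at both ends, then $H=h\circ\wh E$ is smooth on $M$. Its time-one map conserves energy and has two zero exponents. We compose this map with small rotations of the energy--time plane, placed on homoclinic orbits. Almost every unstable curve then crosses the stable manifold of a cylinder of periodic orbits. We show that the crossing points spread over all energies, which gives ergodicity. If two exponents were still zero, the same argument would produce a probability measure on $\R P^1$ invariant under two incompatible rotations.

\subsection{Discussion}

Hyperbolic Bernoulli symplectomorphisms are known on special four-manifolds. Examples are products of Katok's maps, Anosov automorphisms of the torus, and the perturbations of toral automorphisms in \cite{AV}. In the presence of a circle action, the Anosov--Katok method \cite{AK} gives ergodic examples of zero entropy. On an arbitrary symplectic manifold, Liang--Yang \cite{LY} obtain nonzero exponents on a set of positive volume. We know of no published construction of even an ergodic smooth symplectomorphism of an arbitrary closed symplectic four-manifold. Near the identity, Berger--Turaev \cite{BT} obtain positive entropy on surfaces, and Chen--Hu--Yang \cite{CHY} obtain volume-preserving hyperbolic examples in dimension at least five. For the $C^1$-generic picture see \cite{ACW}.

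Several of our tools are borrowed. The flow is a relative of the linked twist maps of Burton--Easton \cite{BE}, and the tube is a plug of the kind used in \cite{ABHS}. The cone arguments go back to Wojtkowski \cite{Wo}, Burns--Gerber \cite{BG} and Katok--Burns \cite{Ka94}. The rotations are scattering maps in the sense of \cite{DLS}. Related mechanisms yield topological transitivity in \cite{NP,Pa}. The ergodicity argument is modeled on the ergodic homoclinic classes of \cite{HHTU}, with a cylinder in place of a periodic point. The use of Ledrappier's invariance principle \cite{Le} to exclude zero central exponents follows Avila--Viana \cite{AV}.

\paragraph*{Organization of the paper.} Section \ref{s:prelim} states the results we quote and derives some consequences. Section \ref{s:flow} proves Theorem \ref{thm:flow}, together with an estimate which lets its hyperbolicity survive perturbation. Section \ref{s:main} proves Theorem \ref{thm:main}.

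\section{Preliminaries}\label{s:prelim}

The letters $c,C$ in estimates denote positive constants which may change from line to line.

\subsection{Symplectic geometry}

Our convention is $\iota_{X_H}\omega=-dH$. From now on $(M,\omega)$ is a closed connected symplectic four-manifold.

\begin{thm}[Opshtein \cite{Op}]
There are closed connected embedded symplectic surfaces $\Sigma_1,\dots,\Sigma_k\subset M$, $k\geq2$, and numbers $a_i>0$ with $[\omega]=\sum a_i\PD[\Sigma_i]$. The surfaces intersect transversely and positively, there are no triple points, and $D=\bigcup\Sigma_i$ is connected.
\end{thm}

\noindent The surfaces constructed in \cite{Op} are Donaldson divisors of rational forms close to $\omega$. This is why they are connected and meet pairwise. We call their intersection points \tb{crossings}. After a small isotopy \cite[Lemma 2.3]{Go}, each crossing has a Darboux chart in which the two surfaces are the coordinate axes.

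The next lemma is the form of Biran's decomposition \cite{Bi} used in \cite{Op}.

\begin{lemma}\label{lem:basin}
There are an open set $U\subset M\setminus D$ of full measure, a primitive $\lambda$ of $\omega|_U$, and a decomposition $U=\bigcup_iU_i$ with the following properties.
\begin{enumerate}
\item $U_i=V_i\times(0,1)$, where $V_i$ is a principal $\R/a_i\Z$-bundle over the surface $S_i$ obtained from $\Sigma_i$ by removing an open disk around each crossing. On $U_i$ we have $\lambda=u_i\beta_i$, where $u_i$ is the second coordinate and $\beta_i$ is a connection form whose curvature is an area form.
\item $U_i$ and $U_j$ meet along the products of $(0,1)$ with their common boundary tori. Near such a product there are coordinates $u=u_i$, $v=u_j$, $\alpha\in\R/a_i\Z$, $\alpha'\in\R/a_j\Z$ in which $\lambda=u\,d\alpha+v\,d\alpha'$ and $U_i=\{u\geq v\}$. The two circle actions are generated by $\partial_\alpha$ and $\partial_{\alpha'}$.
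\item The function equal to $u_i$ on $U_i$, to $1$ on $D$, and to $0$ elsewhere is continuous on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
A neighborhood of $\Sigma_i$ carries a Hamiltonian circle action which rotates the normal disks and is standard in the charts at the crossings. Let $h_i$ be its moment map, vanishing on $\Sigma_i$. Off $\Sigma_i$, a Thom form of $\Sigma_i$ is the differential of a cut-off angular form. Since $[\omega]=\sum a_i\PD[\Sigma_i]$, it follows that $\omega$ has a primitive $\lambda$ on $M\setminus D$ whose integral over a circle orbit is $h_i-a_i$. By adding exact forms we first arrange that $\lambda=(h_i-a_i)d\theta_i+(h_j-a_j)d\theta_j$ near the crossings. Then, by averaging, we make $\lambda$ invariant near each $\Sigma_i$.

The Liouville field $Z$ of $\lambda$ now commutes with the actions, and $u_i=1-h_i/a_i$ satisfies $Zu_i=u_i$. Thus $Z$ points toward $D$, and its backward flow is complete. Let $U$ consist of the points which reach $D$ in finite forward time. The rest of $M\setminus D$ is compact and invariant under a volume-expanding flow, so it is null. Take $V_i=\{u_i=1-\epsilon\}\cap\bigcap_j\{u_j\leq u_i\}$, where the condition on $u_j$ is imposed near the crossings. Put $\alpha=-a_i\theta_i$ and $\alpha'=-a_j\theta_j$, and extend everything along the flow of $Z$.
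\end{proof}

\subsection{Pesin theory}\label{ss:pesin}

Let $f$ be a volume-preserving diffeomorphism of a closed manifold. Almost every point at which the largest exponent is positive and simple lies on a strong unstable manifold of dimension one, tangent to the top Oseledets line. We call it an \tb{unstable curve}. \tb{Stable curves} are the unstable curves of $f^{-1}$. We use the following results of Pesin \cite{Pe76,Pe77}, see also \cite{BP}.
\begin{itemize}
\item \tb{(absolute continuity):} The points with unstable curves are exhausted, up to a null set, by countably many compact blocks. On each block the local curves vary continuously in the $C^1$ topology. The holonomy along them between transverse hypersurfaces is absolutely continuous, and its Jacobian tends uniformly to $1$ as the hypersurfaces approach each other in $C^1$.
\item \tb{(Bernoulli property):} If $f$ is hyperbolic and all its positive powers are ergodic, then $f$ is Bernoulli.
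\end{itemize}

Let $\cU$ be a measurable invariant collection of unstable curves and let $W$ be a hypersurface. The \tb{trace} of $\cU$ on $W$ is the set of points where curves of $\cU$ cross $W$ transversely. By absolute continuity, it has positive measure in $W$ if the curves that cross fill a set of positive volume. A compact subset $G$ of the trace is \tb{regular} if short arcs of the curves through $G$ are the images, under one iterate of $f$, of arcs from one block. Up to a null set, the trace is a countable union of regular sets.

\begin{lemma}\label{lem:trace}
Let $G$ be regular, and let $W_N\to W$ in $C^1$ be graphs over $W$. Let $G_N\subset W$ be the projection of the set where the arcs through $G$ meet $W_N$. Then $1_{G_N}\to1_G$ in $L^1$.
\end{lemma}

\begin{proof}
The measure of $G_N$ tends to that of $G$, and $G_N$ eventually lies in any given neighborhood of the compact set $G$.
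\end{proof}

The next lemma is a version of an argument in \cite{BG,Ka94}.

\begin{lemma}\label{lem:long}
Let $\cC$ be a continuous field of closed convex cones on an open set $O$, and let $\chi$ be a bounded smooth function on $O$ with $d\chi>0$ on $\cC\setminus0$. Assume the following.
\begin{enumerate}
\item Almost every point of $O$ has an unstable curve, whose tangent there lies in the interior of $\pm\cC$.
\item There are $c_n\to\infty$ such that for large $n$, if $z,f^nz\in O$ and $v\in\cC_z$, then $Df^nv\in\pm\cC$ and $|d\chi(Df^nv)|\geq c_n\,d\chi(v)$.
\end{enumerate}
Then the unstable curve of almost every $z\in O$, followed from $z$ in either direction, leaves $O$, and it is tangent to $\pm\cC$ until it does so.
\end{lemma}

\begin{proof}
Let $O_k$ be the set of points which have, on both sides, an unstable arc in $O$ tangent to $\pm\cC$ along which $\chi$ varies by at least $1/k$. These sets exhaust $O$ up to a null set. For almost every $z\in O_k$ we have $f^{-n}z\in O_k$ for arbitrarily large $n$. The images under $f^n$ of the two arcs at $f^{-n}z$ are tangent to $\pm\cC$ wherever they lie in $O$. If one of them stayed in $O$, then $\chi$ would vary along it by at least $c_n/k$, which is impossible for large $n$.
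\end{proof}

\subsection{The invariance principle}

\begin{thm}[Ledrappier \cite{Le}, see also \cite{AV}]\label{thm:Le}
Let $F$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\zeta$ be a measurable partition such that $F(\zeta(z))\subset\zeta(Fz)$ and the partitions $F^n\zeta$ together separate points. Consider a log-integrable $\mathrm{SL}(2,\R)$-cocycle which is constant on the atoms of $\zeta$ and has zero exponents. Then every invariant measurable family of probability measures on $\R P^1$ is almost everywhere constant on the atoms of $\zeta$.
\end{thm}

A curve $\gamma\subset M$ carries the plane bundle $Q_\gamma=(T\gamma)^\omega/T\gamma$. Suppose a symplectomorphism has exponents $\lambda_1>0=0>-\lambda_1$, and let $E^0$ be the Oseledets plane of the zero exponent. Then $E^0$ projects isomorphically to $Q_\gamma$, for both the stable and the unstable curve $\gamma$.

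\begin{lemma}\label{lem:IP}
Let $f$ be an ergodic symplectomorphism of $M$ with exponents $\lambda_1>0=0>-\lambda_1$. There is an invariant measurable family $m_z$ of probability measures on $P(E^0_z)$ with the following property. Almost every stable curve $\gamma$ carries a continuous family $m^s$ of measures on $P(Q_\gamma)$, these families are $f$-invariant, and $m^s=m$ almost everywhere. The same holds for unstable curves, with families $m^u$.
\end{lemma}

\begin{proof}
An invariant family $m$ exists by the Krylov--Bogolyubov argument. The forward images of a local stable curve shrink exponentially, and so do the angles between their tangent lines. The cocycle on $Q_\gamma$ and its inverse grow subexponentially. Hence the linear holonomies $\lim_n(Df^n_{z'})^{-1}\circ I_n\circ Df^n_z$ exist on $Q_\gamma$, where $I_n$ is a local symplectic identification of the nearby fibers (compare \cite{Vi}). They are invariant and continuous along $\gamma$.

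Choose a block of positive measure on whose local curves the holonomies are bounded. Let $S$ be the union of these curves inside a small ball, and let $\zeta_0$ be the partition into these curves and $M\setminus S$. For almost every radius of the ball, $\zeta=\bigvee_{n\geq0}f^{-n}\zeta_0$ is generating, and $\bigcup_nf^{-n}\zeta(f^nz)$ is the whole stable curve of almost every $z$ \cite{LS}. Pass to the first return map to $S$, and trivialize $Q_\gamma$ along each curve of $S$ by holonomy. The resulting cocycle is constant on atoms and has zero exponents. It is log-integrable by Kac's formula. By Theorem \ref{thm:Le}, $m$ is holonomy invariant on atoms. Extending it by holonomy gives $m^s$. The same argument for $f^{-1}$ gives $m^u$.
\end{proof}

\section{Constructing the flow}\label{s:flow}

Here we prove Theorem \ref{thm:flow}. We cut $U$ into toric pieces, put an integrable Hamiltonian on them, join them by a tube, and estimate the derivative of the resulting flow.

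\subsection{The pieces}

Consider the connected graph whose vertices are the $\Sigma_i$ and whose edges are the crossings. Choose a spanning tree, and detach one end of every other edge. This gives a tree with one edge for each crossing. Its vertices divide the crossings on each $\Sigma_i$ into \tb{classes}: each detached end is a class, and the remaining ends form one class.

Choose a connected graph $\Gamma_i\subset\Sigma_i$ whose faces are disks containing one crossing each. We require that each class has a \tb{special vertex}, with exactly one corner in each face of the class and no other corners. To obtain such a graph, start with one face per class. Inside each face, join a new vertex to the boundary by edges which separate the crossings.

Give the edges lengths so that the face around a crossing with $\Sigma_j$ has perimeter $a_j$. For this, make all edges short and add to each face a dangling edge of the right length, away from the special vertices. Attach a flat cylinder of height $l_i$ to the boundary of each face. We choose $l_i$ so that the total area is that of $(S_i,d\beta_i)$. At a cone point of angle $k\pi$ use the chart $(r,\theta)\mapsto(r\sqrt{k/2},2\theta/k)$, in which the area form is smooth. By Moser's theorem we may identify this surface with $(S_i,d\beta_i)$. We do so in such a way that the flat coordinates $(\alpha',\sigma)\in\R/a_j\Z\times[1-l_i,1]$ of each cylinder agree with $(\alpha',v/u)$ near $\sigma=1$. The graph $\Gamma_i$ is then $\{\sigma=1-l_i\}$.

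Over each cylinder, extend $\alpha$ so that $\beta_i=d\alpha+\sigma\,d\alpha'$, and put $v=\sigma u$. The parts of $U$ lying over the $\Gamma_i$ are the \tb{walls}. Their complement has one component for each crossing, called a \tb{piece}. On a piece put
$$e=\tfrac12(u+v),\quad y=u-v,\quad t=\alpha+\alpha',\quad x=\tfrac12(\alpha-\alpha'),\qquad\text{so that}\quad\lambda=e\,dt+y\,dx.$$
The piece is the product of the $(t,x)$-torus with the region
$$0<e+\tfrac12|y|<1,\qquad -l_j<\frac{y}{e+|y|/2}<l_i.$$

Mark a point of $V_i$ over each special vertex. Each of the two ends of a piece sees one marked point. We may assume that both have $(t,x)=(0,0)$. Indeed, adding to $(\alpha,\alpha')$ the gradient of a $1$-homogeneous function of $(u,v)$ does not change $\lambda$, and this function may be given any linear values near the two ends. The sets $\{t=x=0\}$ then join up to form the product of a tree with $(0,1)$.

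\begin{rem}\label{rem:flat}
Suppose a function is smooth up to the boundary in the coordinates of each piece, and vanishes to infinite order on the walls. Then it is smooth on $U$, because the derivatives of these coordinates blow up at most polynomially at the cone points.
\end{rem}

\subsection{The integrable Hamiltonian}

Fix a piece. Let $\rho_1$ be a smooth probability density on $\R$ with mean zero, positive exactly on $(-l_j,l_i)$. Assume that it equals $\exp(-1/r)$ at small distance $r$ from either end of this interval. For $E\in(0,1)$ put $\delta=\epsilon_0(1-E)$ and
$$\varphi(E,Y)=1-\tfrac12\int\big(\delta|Y-s|+(1-\delta)|Y-\delta s|\big)\rho_1(s)\,ds.$$
Then $\rho:=-\varphi_{YY}$ is positive on $(-l_j,l_i)$ and equals $\delta\rho_1$ near the ends. Outside this interval $\varphi=1-|Y|/2$. On compact ranges of $E$ we have
\begin{equation}\label{eq:mixed}
|\varphi_{YE}|\leq C\rho.
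\end{equation}
Moreover $|\varphi_E|\leq C\epsilon_0$, and concavity gives $\varphi-Y\varphi_Y\geq\varphi(E,0)\geq1-C\epsilon_0$. We fix $\epsilon_0$ so small that
$$\nu^{-1}:=\varphi-Y\varphi_Y+E\varphi_E>0.$$
Since $\varphi\to1-|Y|/2$ as $E\to1$, the equations
$$e=E\varphi(E,Y),\qquad y=EY$$
define coordinates $(E,Y)\in(0,1)\times(-l_j,l_i)$ on the above region. On the walls $E$ agrees with $u_i$ to infinite order. By Remark \ref{rem:flat}, $E\colon U\to(0,1)$ is a smooth proper submersion. Its Hamiltonian field is $X_E=\nu(\partial_t-\varphi_Y\partial_x)$.

We measure tangent vectors by $dE$ and the forms
$$A=dx+\varphi_Y\,dt,\qquad B=dY,\qquad T=\nu^{-1}dt+YA.$$
They satisfy $A(X_E)=B(X_E)=0$ and $T(X_E)=1$. On a wall, $(A,B)$ is the flat coframe of $S_i$ up to a common sign, and $T=\lambda/E$. So the forms of adjacent pieces match up to this sign. By Cartan's formula, the components of a vector carried by the flow satisfy
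\begin{equation}\label{eq:flight}
\dot A=\nu(\rho B-\varphi_{YE}\,dE),\qquad\dot B=0,\qquad\dot T=-\nu E\varphi_{YE}B+O(|dE|).
\end{equation}
In particular, on a level the flow acts on $(A,B)$ as a positive horizontal shear.

\subsection{Joining the pieces}

For each piece take the strip $\R\times[-l_j,l_i]$ with coordinates $(x,Y)$. At each special vertex, glue the ends of the incident strips half-line to half-line, in the cyclic order of the corners. The result is a plane $N$ with cone points and area form $dY\wedge dx$. The set $\{x=0\}$ is our tree. The other sets $\{|x|=\const\}$ are circles around the tree, all of the same length $\ell$.

Fix a smooth odd function $g_0$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Assume that $g_0'>0$ on $(1,2)$, and that $g_0'=\exp(-1/r)$ at small distance $r$ from the ends of this interval.

\begin{prop}\label{prop:tube}
There are a small positive function $w(E)$ and a proper submersion $\wh E\colon U\to(0,1)$, equal to $E$ outside a thin \tb{tube} around $\{t=x=0\}$, with the following property. An orbit of $\wh E$ enters and leaves the tube like an orbit of $E$ which, on reaching $t=0$, \tb{jumps} along the circle $\{|x|=\const\}\subset N$ by
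$$Y\mapsto Y+g(x,E),\qquad g(x,E)=\ell\,g_0\big(x/w(E)\big),$$
and is shifted slightly in time. The shift is piecewise smooth in $(x,Y,E)$, with bounded derivatives on compact ranges of $E$.
\end{prop}

\begin{proof}
\tb{Step 1.} We construct a flow box. Given $(x,Y,s,E)$, start at the point with coordinates $(x,Y,E)$ on $\{t=0\}$ and follow $X_E$ for time $s-xY$. In these coordinates
\begin{equation}\label{eq:box}
\omega=d(E\vartheta),\qquad\vartheta=ds+\lambda_0,\qquad\lambda_0=-x\,dY.
\end{equation}
At the points of $\{t=0\}$ we have $A=dx$ and $T=\vartheta$.

Near a special vertex let $Y_0$ be $Y$ minus its value at the vertex. The form $\lambda_0+d(xY_0/2)$ is the radial primitive of the area form, so it is smooth on $N$. Suppose for a moment that $\varphi$ were exactly $1-|Y|/2$ near the wall. Then our map would identify $N$ with $S_i$ near the vertex, and $\vartheta$ with $\beta_i$. It would therefore be a local diffeomorphism, with $s-xY_0/2$ as the smooth fiber coordinate. The actual map differs from this one by terms which vanish to infinite order on the walls. By Remark \ref{rem:flat} it embeds a neighborhood of $\{x=s=0\}$ in $N\times\R\times(0,1)$ into $U$.

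\tb{Step 2.} We rescale a fixed disk into this neighborhood. Let $r$ be the distance to the nearest vertex of $N$. Let $\chi_0$ be a cutoff which equals $1$ near $0$ and has very small support. For $0<w\leq1$ put
$$\gamma_w=\chi_0(r/w)\,xY_0/2,\qquad\lambda_w=\lambda_0+d\gamma_w.$$
The form $\lambda_w$ is smooth, and it equals $\lambda_0$ for $|x|\geq w$. We have $|\gamma_w|\leq Cw^2$ and $|\partial_w\gamma_w|\leq Cw$. Let $Z_w$ be the Liouville field of $\lambda_w$, and solve $w\,\partial_w\Phi_w=Z_w\circ\Phi_w$ with $\Phi_1=\id$. Then $\Phi_w(x,Y)=(wx,Y)$ for $|x|\geq1$, and
$$\Phi_w^*\lambda_w=w(\lambda_1+dF_w),\qquad\text{where}\quad F_1=0,\quad\partial_wF_w=w^{-1}(\partial_w\gamma_w)\circ\Phi_w.$$
So $F_w$ is bounded uniformly in $w$.

Now let $w=w(E)$ and $q(E)=Ew(E)$. Parametrize $\{|x|\leq3w\}$ by the disk $\{|x|\leq3\}$ using $\Phi_w$. Since $\lambda_w(Z_w)=0$, equation \eqref{eq:box} becomes
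$$\omega=d(q\lambda_1)+dE\wedge d\big(s-\gamma_w\circ\Phi_w+q'F_w\big).$$
By Moser's theorem the disk has polar action-angle coordinates $(I,\theta)$ such that $I=\ell x$ and $d\theta=-dY/\ell$ for $x\geq1$, and likewise with opposite signs for $x\leq-1$. The form $\lambda_1-I\,d\theta$ is exact. Hence, with $J=q(E)I$,
$$\omega=dJ\wedge d\theta+dE\wedge d\tilde s,\qquad\tilde s=s+O(w^2+|q'|).$$
Here $\tilde s-s$ does not depend on $s$, and the constant does not depend on the function $w$.

\tb{Step 3.} We insert the twist. Fix a smooth function $b(E,\tilde s)$ with $\int b\,d\tilde s=1$, supported well inside the time range of the flow box. Define $\kappa$ by $\kappa'(I)=g_0(I/\ell)-1$ and $\kappa=0$ for $I\geq2\ell$. Define $\wh E$ implicitly by
$$E=\wh E+b(\wh E,\tilde s)\,q(\wh E)\,\kappa\big(J/q(\wh E)\big).$$
We can choose $q>0$ with $q$ and $|q'|$ below any prescribed positive continuous function on $(0,1)$. For such a choice the $\wh E$-derivative of the right side is close to $1$, and so is $q(\wh E)/q(E)$. Also $|\wh E-E|$ is small compared with $\min(E,1-E)$. Thus $\wh E$ is a proper submersion which equals $E$ near the boundary of the box.

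On a level of $\wh E$ we have $\omega=dJ\wedge(d\theta+b\kappa'\,d\tilde s)$. So a passage preserves $J$ and changes $\theta$ by $-\kappa'$. Modulo a full turn, this is the stated jump. The time shift is $\partial_E\big(q\kappa(J/q)\big)$, corrected by the change in the offset between the sections $\{\tilde s=0\}$ and $\{t=0\}$. The correction vanishes unless $w\leq|x|\leq2w$, and there it is piecewise smooth.
\end{proof}

By Lemma \ref{lem:basin} (iii), $\wh E$ extends continuously to $M$. We call $\{t=0,\ w<|x|<2w\}$ the \tb{annulus}. The parts of an orbit between its jumps in the annulus are \tb{flights}.

\subsection{The derivative of the flow}

Up to a common sign of $A$ and $B$, a jump acts by
\begin{equation}\label{eq:jump}
A\mapsto A,\qquad B\mapsto B+g_xA+g_E\,dE,\qquad T\mapsto T-Eg_EA+O(|dE|).
\end{equation}
Here $g_x\geq0$, and $|g_E|\leq Cg_x$ on compact ranges of $E$. To check the last formula, let $\varkappa$ be the change of $\vartheta$ under the jump. The jump preserves $\omega$ and $E$, so \eqref{eq:box} gives $dE\wedge\varkappa=-E\,d\varkappa=-Eg_E\,dE\wedge dx$. The coefficient of $dE$ in $\varkappa$ is bounded by Proposition \ref{prop:tube}.

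To an orbit segment we associate the ordered product $\Pi$ of the matrices
$$\begin{pmatrix}1&\int\nu\rho\\0&1\end{pmatrix}\ \text{for its flights},\qquad\begin{pmatrix}1&0\\g_x&1\end{pmatrix}\ \text{for its jumps}.$$
Let $|\Pi|$ be the sum of its entries. Every factor dominates the identity matrix entrywise. Therefore $|\Pi|-2$ is superadditive under concatenation of segments.

Orbits may linger near the walls for a long time. The next lemma shows that even then $\Pi$ dominates the rest of the derivative.

\begin{lemma}\label{lem:estimate}
Let $K\subset U$ be compact and disjoint from the walls and the tube. Along an orbit segment of $\wh E$ with both ends in $K$ and duration $L$, the derivative of the flow has the form
$$(A,B)\mapsto\pm\big(\Pi(A,B)+b_1\,dE\big),\qquad dE\mapsto dE,\qquad T\mapsto T+b_2(A,B)+b_3\,dE,$$
where $L+|b_1|+|b_2|+|b_3|\leq C|\Pi|$ and $C$ depends only on $K$.
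\end{lemma}

\begin{proof}
\tb{Step 1.} We reduce the lemma to the bound on $L$. By \eqref{eq:mixed}, \eqref{eq:flight} and \eqref{eq:jump}, the vector $(|A|+C|dE|,\,|B|+C|dE|)$ is at all times dominated entrywise by the image of its initial value under the partial product of $\Pi$. Each increment of $T$ is at most $C$ times the simultaneous increment of this majorant, plus $C|dE|$ per unit time or per passage through the tube. Passages are separated by times at least $c$. Hence $|b_i|\leq C(|\Pi|+L)$.

\tb{Step 2.} We isolate the slow parts of the segment. Fix a small $r_0>0$. Call a flight \emph{fast} if its $Y$-distance from the walls is at least $r_0$. Call a jump \emph{deep} if its $x$-distance from the boundary of the annulus is at least $r_0$. The first and last flights are fast. A fast flight contributes to $|\Pi|-2$ at least $c$ times its duration, and a deep jump contributes at least $c$. After removing these, at most $C|\Pi|$ \emph{slow intervals} remain. By superadditivity it suffices to bound the duration of each by $C|\Pi'|$, where $\Pi'$ is its own matrix.

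A slow interval stays near the walls over one graph $\Gamma_i$. Each time $t$ grows by $a_i$, the orbit closes up except for a horizontal displacement $p$. Here $|p|$ is $a_i$ times the integral of $\rho$ between the wall and $Y$. This is much smaller than $r_0$ and $w$, so the orbit cannot step over the annulus. The jumps in a slow interval are also much smaller than $r_0$, modulo $\ell$.

Consider a point where the boundary of the annulus meets a wall. Near it use coordinates $(\xi,\eta)=\pm(x,Y)+\const$ in which the wall is $\eta=0$ and the annulus is $\xi>0$. Successive turns satisfy
$$\xi_{k+1}=\xi_k+p(\eta_k),\qquad\eta_{k+1}=\eta_k+g(\xi_{k+1}).$$
The function $p$ is increasing, $p(0)=0$, and $|p|$ is convex. The function $g$ is convex, vanishes for $\xi\leq0$, and is positive for $\xi>0$.

If $\eta\geq0$, both coordinates increase until the interval ends. If $\eta<0$, then $\xi$ decreases until either $\eta\geq0$ or the orbit leaves the annulus. In the second case the orbit drifts a bounded distance along the wall to the next such point. In the coordinates of that point $\eta>0$, and we count the drift as turns with $\xi<0$. So, up to boundedly many turns, a slow interval consists of an incoming part with $\eta<0<\xi$ and an outgoing part with $\eta\geq0$. Reversing time turns an incoming part into an outgoing one, so we need only treat the latter.

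\tb{Step 3.} Let an outgoing part have $n$ turns, and put $p_k=p(\eta_k)$ and $g_k=g(\xi_k)$. These sequences are nondecreasing and have bounded sums, so $n(p_1+g_1)\leq C$. The part is followed by a fast flight or a deep jump. Hence $\xi_n\geq r_0/2$ or $\eta_n\geq r_0/2$, and $p_n+g_n\geq c$. By convexity,
$$g_{k+1}\leq g_k+g'(\xi_{k+1})\,p_k,\qquad p_{k+1}\leq p_k+p'(\eta_{k+1})\,g_{k+1}.$$
The coefficients $g'$ and $p'$ are exactly the successive shears in $\Pi'$. Therefore $c\leq p_n+g_n\leq|\Pi'|(p_1+g_1)\leq C|\Pi'|/n$, as required.
\end{proof}

\begin{rem}\label{rem:boxes}
In a flow box over a section $\{t=\const\}$, extend the coordinates $x,Y$ of the section so that they are constant along orbits. Their differentials agree with $A,B$ on the section. The lemma then holds with $(dx,dY)$ in place of $(A,B)$, and with $\Pi$ taken from section to section. We use these coordinates in all flow boxes below, and we write $\|v\|=|dx(v)|+|dY(v)|$.
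\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Fix a level. In each piece $\varphi_Y$ is strictly monotone, so the flow of $E$ is minimal on almost every torus. Hence almost every orbit of $\wh E$ meets the annulus. The walls cut the annulus into rectangles. Flowing them forward or backward just out of the tube gives the \emph{exit} and \emph{entry} rectangles. A jump in the annulus followed by a flight off the walls has a matrix with positive entries. Almost every orbit visits a compact part of an exit rectangle with positive frequency. So $|\Pi|$ grows exponentially along it, and the exponents on the level are $\lambda_1>0>-\lambda_1$.

Let $O$ be a small flow box around a point of an exit rectangle. A long segment ending in $O$ has matrix $\Pi_+\Pi'$, with $\Pi_+$ in a fixed compact set of positive matrices. Choose a closed cone $Q$ inside the open positive quadrant whose interior contains the images of the quadrant under these $\Pi_+$. Vectors in $Q$ are stretched by at least $c|\Pi|$. By Lemma \ref{lem:estimate}, Lemma \ref{lem:long} applies to the time-one map with the cones $\{(dx,dY)\in Q,\ |T|\leq C\|v\|\}$ and $\chi=x+Y$. It applies to the inverse map with the cones $\{dx\geq0\geq dY,\ |T|\leq C\|v\|\}$ and $\chi=x-Y$, because $\Pi_+^{-1}$ maps this quadrant into its interior.

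Thus in $O$ almost all stable and unstable curves have uniform size, and their projections to the section are uniformly transverse. By Hopf's argument, a neighborhood of our point lies in one ergodic component, up to a null set. The same then holds for each exit rectangle, since it is connected, and by symmetry for each entry rectangle. As $|x|$ runs through $(w,2w)$, the jump runs through a full turn. So it takes an open part of every entry rectangle to every exit rectangle. Hence the flow on the level is ergodic.
\end{proof}

\section{Proof of Main result}\label{s:main}

In Section \ref{ss:pert} we define the diffeomorphism. In Section \ref{ss:erg} we show that its powers are ergodic, and in Section \ref{ss:exp} that it is hyperbolic.

\subsection{The perturbation}\label{ss:pert}

On each level the flow preserves a nonatomic ergodic measure whose only zero exponent is in the flow direction. It therefore has a horseshoe, by the flow version \cite{LiY} of Katok's theorem. Choose two distinct hyperbolic periodic orbits with positive multipliers, each with a transverse homoclinic orbit. On each homoclinic orbit choose a point off the walls and the tube. A hyperbolic periodic orbit involves shears of both kinds. So the chosen point is preceded and followed by finite segments whose matrices have all entries greater than $5$.

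All these data persist on nearby levels. Hence we can cover $(0,1)$ by open intervals $I_j$, $j\in\Z$, with compact closures of which only consecutive ones meet, such that the data exist over each $\overline I_j$. Continuations of hyperbolic orbits are unique. Choosing successively between the two candidates, we get pairwise disjoint cylinders $P_j$ of periodic orbits over $\overline I_j$. Each has a \tb{strip} of homoclinic orbits.

Let $H=h\circ\wh E$, where $h'>0$ is a locally finite sum of bump functions on $(0,1)$ with rapidly decreasing coefficients. Then $H$ is smooth on $M$ and as $C^\infty$-small as we wish. Let $f_0$ be its time-one map. From now on we use $H$ as the energy coordinate, also for the intervals $I_j$. Let $L_j(H)$ be the period of $P_j$ under $X_H$. We choose $h'$ so that $L_0$ is constant on a subinterval $I_*\subset I_0$. After multiplying $h$ by a generic constant, Fubini's theorem lets us assume that each $L_j(H)$ is irrational for almost every $H$.

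Around the chosen homoclinic points there are flow boxes
$$B_j=\{|\xi|,|\eta|<r_j,\ H\in I_j,\ -1<\tau<2\},\qquad\omega=d\xi\wedge d\eta+dH\wedge d\tau.$$
In them $X_H=\partial_\tau$, and the sheets $W^s=\{\xi=0\}$ and $W^u=\{\eta=0\}$ lie in the stable and unstable manifolds of $P_j$. To obtain these coordinates, choose area coordinates with these axes on a section of each level, and then adjust the origin of $\tau$.

We take the $r_j$ small enough for three things to hold. First, the boxes are disjoint. Second, every segment running from a box to a box begins and ends with a segment whose matrix lies in a locally fixed compact set of matrices with entries at least $5$. Third, an orbit which leaves $B_j$ along the strip, winds $N$ times around $P_j$ with $N$ large, and comes back along the strip, meets no box on the way.

Let $R_N$ be the return map of $f_0$ to $\{0\leq\tau<1\}$ along such orbits. By Shilnikov's solution of the boundary value problem near a saddle \cite[Chapter 3]{Sh}, it is parametrized by $(\eta,\xi',H,\tau)$:
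\begin{equation}\label{eq:return}
R_N\big(\xi_N,\ \eta,\ H,\ \tau\big)=\big(\xi',\ \eta_N,\ H,\ \tau-T_N\bmod1\big).
\end{equation}
Here $\xi_N,\eta_N,T_N$ are functions of $(\eta,\xi',H)$, and in the $C^1$ topology
\begin{equation}\label{eq:limit}
\xi_N\to0,\qquad\eta_N\to0,\qquad T_N-NL_j(H)\to\varsigma(H).
\end{equation}
The last limit depends on $H$ alone because $R_N$ is symplectic, which gives $dH\wedge dT_N=d\xi'\wedge d\eta_N-d\xi_N\wedge d\eta\to0$.

We will take $f=\psi\circ f_0$. A point of $\{0\leq\tau<1\}$ is then seen just after $\psi$ has acted. To keep the two time directions symmetric, \emph{we always replace stable curves by their images under $\psi^{-1}$}. These are the unstable curves of $\psi^{-1}\circ f_0^{-1}$.

\begin{lemma}\label{lem:cross}
There are open sets $B_j^0\subset B_j$, containing $\{\xi=\eta=0\}$ and defined by conditions on $(\xi,\eta,H)$, with the following property. Let $\psi$ be a Hamiltonian diffeomorphism generated inside $\bigcup_jB_j^0\cap\{\frac13<\tau<\frac23\}$, and let it be sufficiently $C^1$-close to the identity on each $B_j$. Then almost every point of $B_j^0\cap\{0\leq\tau<1\}$ has an unstable curve which crosses $W^s$ transversely and a stable curve which crosses $W^u$ transversely. The crossings lie in $B_j$, at $\tau$-distance less than $\frac14$ from the point.
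\end{lemma}

\begin{proof}
Choose closed cones $Q_j^1,Q_j^2,Q_j^3$ inside the open positive quadrant, each in the interior of the next. We require that the interior of $Q^1_j$ contains the closure of the images of the quadrant under the matrices of all segments from a box to $B_j$. For a small positive continuous function $\epsilon(H)$ and $i=1,2,3$, define on $B_j$ the convex cones
$$\cC^i=\big\{v\ \big|\ (dx,dY)\in Q^i_j,\ \ |dH|\leq i\epsilon\|v\|,\ \ |d\tau|\leq i\epsilon^{-1}\|v\|\big\}.$$
They are preserved by $f_0$ inside a box.

Consider an orbit of $f_0$ which leaves a box and next enters one after $n$ steps. Its derivative differs from that in Lemma \ref{lem:estimate} by the term $nh''dE$ in the component $T$. This term is also $O(|\Pi|)\,dE$, because $n\leq C|\Pi|$. Let $v\in\cC^3$ have image $v'$. The matrix $\Pi$ stretches $(dx,dY)$ by at least $\max(5,c|\Pi|)$, while $dH$ contributes at most $C\epsilon|\Pi|\|v\|$. So for small $\epsilon$ the $(dx,dY)$-part of $v'$ lies in $\pm Q^1$, and
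$$\|v'\|\geq\max(4,c|\Pi|)\|v\|,\qquad|dH(v')|\leq\tfrac34\epsilon\|v'\|,\qquad|d\tau(v')|\leq\big(\tfrac34\epsilon^{-1}+C\big)\|v'\|.$$
Thus $v'\in\pm\cC^1$. The constants are locally uniform in $H$, and $f_0$ preserves $H$, so one function $\epsilon$ works for all boxes. We require that $D\psi$ maps $\cC^1$ uniformly into the interior of $\cC^2$, maps $\cC^2$ into $\cC^3$, and shrinks $\|v\|$ on $\cC^2$ by at most a factor of $2$.

The first return of $f$ to $B_j\cap\{0\leq\tau<1\}$ now maps $\cC^2$ uniformly into the interior of $\pm\cC^2$, and it at least doubles $\|v\|$. So the largest exponent is positive and simple, and its Oseledets line lies in the interior of the cone \cite{Ru}.

Next we check hypothesis (ii) of Lemma \ref{lem:long} for $O=B_j$, the cones $\cC^2$, and $\chi=x+Y$. Fix $k$. During its first $k$ returns to the boxes, an orbit from $B_j$ stays in a compact range of energies. So a sufficiently long segment either has $k$ returns, and expands by at least $2^{k-1}$, or has a very long return in this range. In the second case it expands as much as we wish, since $|\Pi|\geq cn$ for a return of $n$ steps. Hence almost every unstable curve reaches the boundary of $B_j$ in both directions, tangent to $\pm\cC^2$.

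On each level the stable direction of $P_j$ satisfies $dx\,dY\leq0$. So $\cC^2$ is transverse to $W^s$ if $\epsilon$ is small. Consequently such a curve crosses $W^s$ nearby whenever it passes close enough to $\{\xi=\eta=0\}$. This condition, together with its counterpart for reversed time, defines $B_j^0$ independently of $\psi$.
\end{proof}

We now define $\psi$. In each rectangle $I_j\times(\frac13,\frac23)$ choose a locally finite family of disjoint closed round disks. We require that the concentric disks of a quarter of the radius project onto a cover of $I_j$. For $j=0$ let one disk be centered at an energy $H_*$ in the interior of $I_*$. Add to the family a non-round ellipse, disjoint from the disks and centered at the same energy.

For each member $\Delta$ of these families let $\Delta'$ be its concentric copy of half the size. Let $k_\Delta(H,\tau)$ be supported in $\Delta$ and equal on $\Delta'$ to the quadratic form which defines $\Delta$. Let $\chi_\Delta(\xi,\eta)$ be a cutoff, equal to $1$ near the origin, such that $\chi_\Delta k_\Delta$ is supported in $B_j^0$. Let $\psi$ be the time-one map of $\sum_\Delta\epsilon_\Delta\chi_\Delta k_\Delta$. We choose $\epsilon_\Delta>0$ so small that this sum is smooth on $M$, is as $C^\infty$-small as we wish, and satisfies the conditions of Lemma \ref{lem:cross}.

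Near the strip we have $\psi=\id\times\Theta$, where $\Theta$ acts on the $(H,\tau)$-plane. On $\Delta'$ the map $\Theta$ is an affine rotation preserving $\Delta'$. We arrange that its angle is a small irrational multiple of $\pi$. Then the following holds.
\begin{itemize}
\item[$(*)$] On $\Delta'$ the map $(H,\tau)\mapsto(H,H\circ\Theta)$ is affine and invertible. Its image contains a neighborhood of the diagonal over the projection of the quarter-size copy of $\Delta$.
\end{itemize}

\subsection{Ergodicity}\label{ss:erg}

\begin{prop}\label{prop:erg}
All positive powers of $f=\psi\circ f_0$ are ergodic.
\end{prop}

\begin{proof}
It suffices to show that $\wt f(z,i)=(fz,i+1)$ is ergodic on $M\times\Z/k\Z$ for each $k$. On $(B_j\cap\{0\leq\tau<1\})\times\Z/k\Z$ replace $\tau$ by $\tau-i\in\R/k\Z$. Then \eqref{eq:return} holds modulo $k$. We take the traces of unstable curves on $W^s$, with coordinates $(\eta,H,\tau)$, and those of stable curves on $W^u$, with coordinates $(\xi,H,\tau)$. A crossing from Lemma \ref{lem:cross} which lies outside $0\leq\tau<1$ is brought into this range by $f^{\pm1}$, which equals $f_0^{\pm1}$ near it.

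For a subset $G$ of a trace, let $|G_H|$ be the area of its slice at energy $H$. By \eqref{eq:limit} and the ergodic theorem for the irrational rotation by $L_j(H)$,
\begin{equation}\label{eq:average}
\frac1n\sum_{N\leq n}\phi(\xi',H,\tau-T_N)\longrightarrow\frac1k\int_0^k\phi(\xi',H,\tau)\,d\tau\qquad\text{in }L^1
\end{equation}
for every bounded measurable $\phi$. The same holds with $\xi'=0$ fixed.

\tb{Step 1.} \emph{If an invariant collection of unstable curves has a trace of positive measure, then the slices of the trace have positive area for almost every $H\in I_j$.}

Let $Z\subset I_j$ be the set of energies with slices of positive area, and let $G$ be a regular subset of the trace. Apply Lemma \ref{lem:trace} to the graphs $W_N=\{\xi=\xi_N(\eta,0,H)\}$. The map $R_N$ sends $W_N$ diffeomorphically into $W^s$, close to the strip. Fix $\Delta$, and consider the points of $W_N$ over $G_N$ with $(H,\tau-T_N)\in\Delta'$. For large $N$, invariance implies that $\psi\circ R_N$ sends them into the trace. Almost every point of the trace has energy in $Z$. So if $\phi$ is the indicator function of $\Delta'\cap\{H\circ\Theta\notin Z\}$, then
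$$\int1_{G_N}(\eta,H,\tau)\,\phi(H,\tau-T_N)=0.$$
Averaging over $N$ and using \eqref{eq:average}, we get $\int|G_H|\,\phi(H,\tau)=0$. As $G$ is arbitrary, $H\in Z$ implies $H\circ\Theta\in Z$ almost everywhere on $\Delta'$. By $(*)$, the set $Z$ is null or conull near each point of $I_j$. Since $I_j$ is connected and $Z$ is not null, it is conull.

By symmetry the same statement holds for stable curves.

\tb{Step 2.} \emph{Let $G\subset W^s$ and $F\subset W^u$ be regular, with $\int|G_H||F_H|\,dH>0$. Then for infinitely many $N$ there is a set of positive volume of points $z$ such that $z$ lies on an arc through $G$ and $R_Nz$ lies on an arc through $F$.}

Use the parameters $(\eta,\xi',H,\tau)$. For fixed $\xi'$ the points $z$ form a graph converging to $W^s$. For fixed $\eta$ the points $R_Nz$ form a graph converging to $W^u$. By Lemma \ref{lem:trace}, the parameters in question have measure
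$$\int1_G(\eta,H,\tau)\,1_F(\xi',H,\tau-T_N)+o(1).$$
By \eqref{eq:average}, the averages over $N$ tend to $\frac1k\int|G_H||F_H|\,dH>0$.

\tb{Step 3.} Let $\Lambda_j$ be the union of the $\wt f$-orbits which meet $B_j^0\times\Z/k\Z$. Suppose that $\wt f$ is not ergodic on $\Lambda_j$. Then there are a continuous function and a number $a$ such that two invariant sets meet $\Lambda_j$ in positive measure: the set $X$ where its backward average is less than $a$, and the set $X'$ where its forward average is greater than $a$. The set $X\cap X'$ is null.

The set $X$ is saturated by unstable curves, and $X'$ by stable ones. By Lemma \ref{lem:cross}, both collections have traces of positive measure. By Step 1, these traces contain regular sets to which Step 2 applies. So a set of points $z$ of positive volume satisfies $z\in X$ and $\psi R_Nz\in X'$. Since $\psi R_Nz$ lies on the orbit of $z$, such points belong to $X\cap X'$. This contradiction shows that $\wt f$ is ergodic on $\Lambda_j$.

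By Theorem \ref{thm:flow}, almost every orbit of the flow meets $\bigcup_jB^0_j$. Then so does almost every orbit of $f_0$, since the boxes have length greater than one in $\tau$. The maps $f$ and $f_0$ agree until this happens, so $\bigcup_j\Lambda_j$ has full measure. For the same reason, at energies in $I_j\cap I_{j+1}$ a set of orbits of positive measure passes directly from $B^0_j$ to $B^0_{j+1}$. Hence all the $\Lambda_j$ coincide up to null sets, and $\wt f$ is ergodic.
\end{proof}

\subsection{The central exponents}\label{ss:exp}

\begin{prop}\label{prop:hyp}
The diffeomorphism $f$ is hyperbolic.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cross} and Proposition \ref{prop:erg}, the exponents are constants $\pm\lambda_1,\pm\lambda_2$ with $\lambda_1>\lambda_2\geq0$. Suppose that $\lambda_2=0$, and let $m,m^u,m^s$ be given by Lemma \ref{lem:IP}. We transport $m^s$ by $\psi^{-1}$ together with the stable curves.

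If a curve $\gamma$ is transverse to $\ker d\xi$, then $Q_\gamma\cong(T\gamma)^\omega\cap\ker d\xi$, and $(dH,d\tau)$ identifies this plane with $\R^2$. In this way $m^u$ becomes a function on the trace in $W^s$, with values in the probability measures on $\R P^1$. Using $\ker d\eta$, we view $m^s$ likewise as a function on the trace in $W^u$. By Lusin's theorem we may restrict attention to regular sets on whose arcs these functions are jointly continuous.

We work in $B_0$, with $k=1$ and energies in $I_*$. There $L_0$ is constant, so $dT_N\to\varsigma'(H)\,dH$. Let $\mathsf S_H$ be the shear $(dH,d\tau)\mapsto(dH,d\tau-\varsigma'(H)\,dH)$.

\tb{Step 1.} \emph{On the trace, $m^u$ is almost everywhere equal to a function $m(H)$ of the energy.}

Let $z$ be a typical point as in Step 2 of the previous proof. The stable line at $R_Nz$ is uniformly transverse to $W^u$. By \eqref{eq:return} and \eqref{eq:limit}, the stable line at $z$ therefore tends to $\R\partial_\eta$ as $N\to\infty$. The plane $E^0_z$ is symplectically orthogonal to the stable and unstable lines. So it approaches $(T\gamma)^\omega\cap\ker d\xi$, where $\gamma$ is the unstable curve of $z$. The symmetric statement holds at $R_Nz$. On these two planes $d\eta$ and $d\xi'$ are bounded in terms of $(dH,d\tau)$. Hence, in these coordinates, $DR_N$ acts between them as $\mathsf S_H+o(1)$.

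Since $m$ is invariant, the value of $m^s$ on the arc of $R_Nz$ differs by $o(1)$ from the image under $\mathsf S_H$ of the value of $m^u$ on the arc of $z$. Consequently $\int|G_H||F_H|\,dH=0$ whenever the values of $(\mathsf S_H)_*m^u$ on $G$ and those of $m^s$ on $F$ lie in disjoint compact sets. The space of measures has a countable base, and both traces have slices of positive area at almost every energy. So on almost every slice $m^u$ is almost everywhere constant.

\tb{Step 2.} We repeat Step 1 of the previous proof, keeping track of $m^u$. The tangent spaces of $W_N$ tend to $\ker d\xi$, and $\psi\circ R_N$ maps them to $\ker d\xi$. Therefore $\psi\circ R_N$ acts on $Q_\gamma$ as $D\Theta\circ\mathsf S_H+o(1)$. On the points of $W_N$ over $G_N$, the family $m^u$ equals $m(H)$ up to an error which tends to zero in measure. At almost every image point it equals $m$ evaluated at the new energy. Averaging over $N$ as before, we obtain
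$$m\big(H\circ\Theta\big)=(D\Theta\circ\mathsf S_H)_*\,m(H).$$
This holds for almost every $(H,\tau)$ with $H\in I_*$ which lies in some $\Delta'$ or has $\tau\notin[\frac13,\frac23]$.

In the second case $\Theta=\id$, so $\mathsf S_H$ preserves $m(H)$. Hence $m(H\circ\Theta)=(D\Theta)_*m(H)$ on each $\Delta'$. Apply this to the round disk and to the ellipse centered at $H_*$. By $(*)$, the function $m$ is almost everywhere constant near $H_*$, and its value is invariant under both rotations. An irrational rotation preserves exactly one probability measure on $\R P^1$, namely the angular measure of its invariant ellipse. The two angular measures are different, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The diffeomorphism $f=\psi\circ f_0$ is Hamiltonian, and both factors can be taken arbitrarily $C^\infty$-close to the identity. By Propositions \ref{prop:erg} and \ref{prop:hyp}, it is hyperbolic and its positive powers are ergodic. By Pesin's theorem it is Bernoulli.
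\end{proof}

\end{document}
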